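# Kohn–Sham ground states are unique and nondegenerate for almost every potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known convergence rates for Kohn–Sham orbitals assume that the linearized problem is invertible. We prove that this assumption holds at every solution of the Kohn–Sham LDA equations for almost every local external potential, with any number of electrons. For almost every potential the ground state is also unique, and the energy grows quadratically away from it, with or without fractional occupations. Optimal Galerkin error estimates follow, with no gap, convexity or stability hypothesis. So does linear convergence of descent methods from every initial guess. "Almost every" cannot be replaced by "every": in an explicit example, standard finite elements lose their convergence rate. The main tool is an algebraic theorem on the linear independence of squared eigenfunctions of a self-consistent Hamiltonian.

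## 1. Introduction

### 1.1 The model

Let $\Omega$ be a bounded connected open subset of $\mathbb R^3$ with $X=H^1_0(\Omega)$, or a flat three-dimensional torus with $X=H^1(\Omega)$. All functions are real. The Coulomb potential $v[f]$ is $f*|x|^{-1}$ in the first case. On the torus it is the mean-zero solution of $-\Delta v=4\pi(f-\bar f)$. Put $D(f,g)=\int f\,v[g]$, so that $0\le D(f,f)\le C\|f\|_2^2$.

The data are a local potential $V\in L^2(\Omega)$ and a nonlocal pseudopotential
$$K=\sum_{j=1}^M\kappa_j\,\zeta_j\otimes\zeta_j,\qquad \kappa_j\in\mathbb R,\quad \zeta_j\in L^2(\Omega).$$
Coulomb singularities in $V$ are allowed, and so is $M=0$.

The exchange-correlation function $e\in C^1([0,\infty))\cap C^\infty((0,\infty))$ satisfies $e(0)=0$ and, for some $\alpha\in(0,1]$,
$$e(t)\ge -C(t+t^{4/3}),\qquad |e''(t)|\le C(1+t^{\alpha-1}).\tag{E1}$$
For the growth and error estimates with fractional occupations we also assume
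$$e''(t)\le C-c\,t^{\alpha-1}\quad\text{for some }c>0.\tag{E2}$$
Dirac exchange $e=-c_Dt^{4/3}$ satisfies both conditions with $\alpha=1/3$. The reduced Hartree–Fock choice $e=0$ satisfies them with $\alpha=1$.

Fix an integer $N\ge1$. Let $\mathcal K$ be the set of operators $\gamma=\sum n_i\,\phi_i\otimes\phi_i$, with orthonormal $\phi_i\in X$, such that
$$0\le n_i\le1,\qquad \sum n_i=N,\qquad T(\gamma):=\sum n_i\|\phi_i\|_{H^1}^2<\infty .$$
Let $\mathcal P\subset\mathcal K$ be the subset of projectors. The density of an operator $A=\sum a_iu_i\otimes u_i$ is $\rho_A=\sum a_iu_i^2$. The energy and the Hamiltonian are
$$E(\gamma)=\operatorname{Tr}\big((-\tfrac12\Delta+K)\gamma\big)+\int V\rho_\gamma+\tfrac12D(\rho_\gamma,\rho_\gamma)+\int e(\rho_\gamma),$$
$$H_\gamma=-\tfrac12\Delta+K+V+v[\rho_\gamma]+e'(\rho_\gamma).$$
The *standard model* minimizes $E$ on $\mathcal P$, and the *ensemble model* minimizes it on $\mathcal K$. We measure errors in the $H^1$-type norm
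$$\|A\|_*=\|(1-\Delta)^{1/2}A\|_{\rm HS}.$$

Let $\mathcal C(H)$ be the linear span of the operators $u\otimes u$, where $u$ ranges over the eigenfunctions of $H$. A state $\gamma\in\mathcal K$ is *stationary* if $\gamma\in\mathcal C(H_\gamma)$.

For $\gamma\in\mathcal P$, stationarity means that its range has an orthonormal basis $\Phi=(\phi_1,\dots,\phi_N)$ solving the Kohn–Sham equations $H_\gamma\phi_i=\varepsilon_i\phi_i$. On the tangent space
$$\mathcal T_\Phi=\{\Psi\in X^N:(\psi_i,\phi_j)=0\text{ for all }i,j\},$$
the second variation is
$$q(\Psi)=\sum_i\langle\psi_i,(H_\gamma-\varepsilon_i)\psi_i\rangle+2D(\Phi\cdot\Psi,\Phi\cdot\Psi)+2\int e''(\rho_\gamma)(\Phi\cdot\Psi)^2.\tag{1}$$
Here $\Phi\cdot\Psi=\sum\phi_i\psi_i$, and the last integrand is zero where $\rho_\gamma=0$.

We call $\gamma$ *nondegenerate* if the bilinear form of $q$ has trivial kernel. This is equivalent to Assumption A3 of Chen, Gong, He, Yang and Zhou [1]. At a minimizer it is equivalent to the coercivity of $q$.

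### 1.2 Previous results

Without nondegeneracy, [1] proves that discrete ground states approach the set of ground states, with no rate, and bounds the energy error. Optimal rates for the orbitals were proved under nondegeneracy by Cancès, Chakir and Maday [2] for plane waves, and in [1] for general Galerkin spaces. The same hypothesis is used for adaptive finite elements [3] and for direct minimization [4]. The authors of [1] state two open problems: whether A3 always holds, and whether the minimizer is unique.

The guaranteed error bounds of [5] concern convex functionals. For the convex reduced Hartree–Fock model, Cancès and Mourad [6] obtain uniqueness at a degenerate Fermi level when the products of the Fermi-level orbitals are independent. They verify this for multiplicity at most three, and for radial potentials without accidental degeneracy. The recent work [7] gives existence and Aufbau results, and uniqueness at positive temperature under convexity.

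Levitt [8] proved convergence of gradient descent for Hartree–Fock using analyticity of the energy, which the LDA lacks. I know of no earlier generic uniqueness or nondegeneracy theorem for the Kohn–Sham LDA model.

### 1.3 New results

Fix a reference potential $V_*\in L^2(\Omega)$ and assume:

**(Z)** There is a ball $B\subset\Omega$ on which $V_*$ is smooth and $\zeta_1,\dots,\zeta_M$ are real analytic and linearly independent.

This covers all-electron models and pseudopotentials with Gaussian-type projectors.

Let $(w_j)$ enumerate the monomials, or on the torus the real Fourier basis. Consider
$$V=V_*+\sum_{j\ge1}t_jw_j.\tag{2}$$
The $t_j$ are independent random variables with Lebesgue densities, and $\sum|t_j|\,\|w_j\|_{C^k}<\infty$ almost surely for every $k$. They may be Gaussian or uniform, and arbitrarily small. "Almost every $V$" refers to any such law.

**Theorem 1.** *For almost every $V$ the following hold.*

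*(a) Every stationary state in $\mathcal P$, ground or excited, is nondegenerate.*

*(b) The standard and ensemble models each have exactly one minimizer.*

*(c) In each model, with minimizer $\gamma_0$, there is $c>0$ such that every admissible $\gamma$ satisfies*
$$E(\gamma)-E(\gamma_0)\ge c\,\|\gamma-\gamma_0\|_*^2 .$$

*Moreover, the potentials for which the standard model has a unique, nondegenerate minimizer form an open dense subset of $L^2(\Omega)$. Without assuming (Z), the data $(V,\zeta_1,\dots,\zeta_M)$ with this property form an open dense subset of $L^2(\Omega)^{M+1}$.*

For a finite-dimensional subspace $S\subset X$, let
$$\eta(S)=\max_i\operatorname{dist}_{H^1}(\phi_i,S),$$
where the $\phi_i$ are the finitely many occupied orbitals of $\gamma_0$.

**Corollary 2 (optimal error estimates).** *For almost every $V$, in either model, there are $\eta_0,c,C>0$ with the following property. If $\eta(S)\le\eta_0$, then every minimizer $\gamma_S$ among admissible states with range in $S$ satisfies*
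$$c\,\eta(S)\le\|\gamma_S-\gamma_0\|_*\le C\eta(S),\qquad c\,\eta(S)^2\le E(\gamma_S)-E(\gamma_0)\le C\eta(S)^2.$$

For an orthonormal frame $\Phi$ with projector $\gamma$, write $E(\Phi)=E(\gamma)$ and $\operatorname{Res}\Phi=(1-\gamma)H_\gamma\Phi\in(X^*)^N$.

**Corollary 3 (convergence from every initial guess).** *For almost every $V$, every sequence of orthonormal frames satisfying, for some $c>0$,*
$$E(\Phi_k)-E(\Phi_{k+1})\ge c\big(\|\Phi_{k+1}-\Phi_k\|_{H^1}^2+\|\operatorname{Res}\Phi_k\|_{X^*}^2\big)\tag{3}$$
*converges in $H^1$, at a geometric rate, to a frame of a stationary state.*

Condition (3) is the usual sufficient-decrease condition for preconditioned descent methods.

The key ingredient is deterministic. For $x\in B$, let $\Bbbk_x$ be the countable field generated over $\mathbb Q$ by all the numbers $\partial^\beta\zeta_j(x)$. Call $V\in L^2$ *transcendental* if it is smooth on $B$ and, for a dense set of $x\in B$, the numbers $\partial^\beta V(x)$, $\beta\in\mathbb N_0^3$, are algebraically independent over $\Bbbk_x$.

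**Theorem 4.** *If $V$ is transcendental and $\gamma\in\mathcal K$ is stationary, then $A\mapsto\rho_A$ is injective on $\mathcal C(H_\gamma)$. Equivalently, the squares of any finite orthonormal family of eigenfunctions of $H_\gamma$ are linearly independent.*

It is folklore that a broken continuous symmetry makes A3 fail. The next result shows that the convergence rate itself can fail, even when the minimizer is unique.

**Theorem 5.** *Let $N=3$, $K=0$ and $e=-c_Dt^{4/3}$. There are a rectangular torus and an analytic $V$ for which both models have the same unique minimizer $\gamma_0$, and $\gamma_0$ is degenerate. For trilinear finite element spaces $S_h$ on a family of uniform meshes, $\eta(S_h)=O(h)$, but every discrete minimizer satisfies*
$$\|\gamma_{S_h}-\gamma_0\|_{\rm HS}\ge c\,h^{2/3}\qquad\text{for small }h.$$

### 1.4 The obstacle, and sources of ideas

A local perturbation of $V$ acts only through the density. It therefore cannot detect, to first order, a change of state that leaves the density fixed. Such changes obstruct the usual genericity arguments, and Theorem 4 excludes them.

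Independence of squared eigenfunctions is known for generic *linear* operators [9, 10]. That does not suffice here, because the effective potential is itself an unknown and need not be generic. For instance, a degenerate Fermi level can persist under all small perturbations of $V$ [6].

The closest precedent is due to Greilhuber and Kepplinger [11]. They show that quadratic relations within one Laplace–Beltrami eigenspace have infinite codimension. We share their idea of differentiating a relation with respect to the operator. We do this algebraically, with a concrete version of Johnson's module of differentials [12]. This handles several eigenvalues, nonlocal terms and self-consistency together.

Section 5 follows the transversality scheme of Uhlenbeck [13]. The use of Alexandrov's theorem in Section 6 is familiar from optimization.

## 2. Preliminaries

**Compactness.** The Sobolev inequality gives $\|\rho_\gamma\|_3\le CT(\gamma)$. By interpolation, $\|\rho_\gamma\|_2\le CT(\gamma)^{3/4}$ and $\int\rho_\gamma^{4/3}\le CT(\gamma)^{1/2}$. Hence
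$$E(\gamma)\ge\tfrac14T(\gamma)-C,\tag{4}$$
uniformly for $(V,\zeta)$ in bounded sets.

Since $-\Delta$ has compact resolvent, a sequence with bounded $T$ has a subsequence converging in trace norm. Its densities converge in $L^1$, and hence in $L^2$. The kinetic energy is lower semicontinuous along this subsequence, and the other terms converge.

Thus both models have minimizers, and minimizing sequences have subsequences converging to minimizers. In the standard model the frames can be taken to converge in $H^1$, because their kinetic energies converge. By (4), the minimal energy $I(V)$ of either model is locally Lipschitz on $L^2$. It is concave, being an infimum of affine functions.

**Expansion of the energy.** Put $r(s,t)=e(t)-e(s)-e'(s)(t-s)$. For states $\gamma,\gamma_0$ with densities $\rho,\rho_0$, and $\sigma=\rho-\rho_0$,
$$E(\gamma)-E(\gamma_0)=\operatorname{Tr}H_{\gamma_0}(\gamma-\gamma_0)+\tfrac12D(\sigma,\sigma)+\int r(\rho_0,\rho).\tag{5}$$
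Taylor's formula, (E1) and the inequality $(1-\theta)s+\theta t\ge\min(\theta,1-\theta)(s+t)$ give
$$|r(s,t)|\le C(t-s)^2\big(1+(s+t)^{\alpha-1}\big).\tag{6}$$
In particular $|r(s,t)|\le C(|t-s|^2+|t-s|^{1+\alpha})$.

It follows that an ensemble minimizer $\gamma_0$ minimizes $\gamma\mapsto\operatorname{Tr}H_{\gamma_0}\gamma$ on the convex set $\mathcal K$. Let $\mu$ be the $N$th eigenvalue of $H_{\gamma_0}$. Let $P_-,P_0,P_+$ be the spectral projectors below, at and above $\mu$. Then
$$P_-\le\gamma_0\le P_-+P_0,\qquad \gamma_0P_0\ne0.\tag{7}$$
So minimizers of both models are stationary and have finite rank.

**Charts.** The maps
$$\mathcal T_\Phi\ni\Psi\mapsto(\Phi+\Psi)(1+\Psi^T\Psi)^{-1/2},$$
where $\Psi^T\Psi$ is the $L^2$ Gram matrix, induce charts that make $\mathcal P$ a separable Hilbert manifold.

By (E1), the function $y\mapsto e(|y|^2)$ is $C^2$ on $\mathbb R^N$, with Hessian $O(1+|y|^2)$. Therefore $E$ is jointly $C^2$ in $(\Psi,V,\zeta)$. At a stationary state its quadratic Taylor term is (1).

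The form $q(\Psi)-\frac12\|\Psi\|_{H^1}^2$ is bounded on $L^4$, and $X\subset L^4$ is compact. So the Hessian is Fredholm of index zero, and it is invertible exactly when its kernel is trivial.

**Null sets.** Write $t\cdot w=\sum_{j\le J}t_jw_j$ for $t\in\mathbb R^J$. Conditioning on $(t_j)_{j>J}$ in (2) gives the following principle.

**(F)** Let $Z\subset L^2$ be universally measurable. Suppose that, for some $J$ and every $V'\in L^2$, the set $\{t\in\mathbb R^J:V'+t\cdot w\in Z\}$ is Lebesgue null. Then almost surely $V\notin Z$.

Almost every $V$ is transcendental. To see this, fix $x\in B$ and $k$, and choose $J$ so that the $k$-jets of $w_1,\dots,w_J$ at $x$ span all $k$-jets. Conditionally on $(t_j)_{j>J}$, a nonzero polynomial in the $k$-jet of $V$ is a nonzero polynomial in $t_1,\dots,t_J$. It therefore vanishes with probability zero. Only countably many polynomials over $\Bbbk_x$, and a countable dense set of points $x$, need to be considered.

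## 3. An algebraic lemma

Let $\mathcal O=\mathbb R[[x_1,x_2,x_3]]$, and let $\mathbb F$ be its field of fractions. Let $\mathcal D=\mathbb F[\partial_1,\partial_2,\partial_3]$ be the ring of linear differential operators with coefficients in $\mathbb F$. It has no zero divisors, since principal symbols multiply. We use the classical Ore property:

**(O)** Given $Q_1,\dots,Q_m\in\mathcal D$ and nonzero $P_1,\dots,P_m\in\mathcal D$, there are $S\ne0$ and $S_1,\dots,S_m$ in $\mathcal D$ with $SQ_i=S_iP_i$ for all $i$.

To prove it, let $p$ bound the orders of the $P_i$ and $Q_i$. On operators of order at most $n$, the map $(S,S_1,\dots,S_m)\mapsto(SQ_i-S_iP_i)_i$ is left $\mathbb F$-linear. Its source has dimension $(m+1)\binom{n+3}3$ and its target has dimension $m\binom{n+p+3}3$. For large $n$ it has a nonzero kernel element. There $S\neq0$, since $S=0$ would force every $S_i=0$.

An element of a left $\mathcal D$-module is *torsion* if a nonzero operator annihilates it. By (O), the torsion elements form a submodule. The quotient by this submodule is torsion-free.

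A *variation* is an additive map $d$ from $\mathcal O$ to a torsion-free left $\mathcal D$-module such that
$$d(gh)=g\,dh+h\,dg,\qquad d(\partial_lg)=\partial_l\,dg.$$
A variation kills every real constant $c$, because $\partial_1dc=0$.

**Lemma 6.** *Let $d$ be a variation. Let $U,u_i,f_i\in\mathcal O$ and $\lambda_i,a_i\in\mathbb R$, for $1\le i\le m$, satisfy*
$$(\Delta+\lambda_i-U)u_i=f_i,\qquad df_i=0,\qquad dU\ne0,\qquad\sum_ia_iu_i^2=0.$$
*Then, for every $\lambda\in\mathbb R$ and all multi-indices $\beta,\beta'$,*
$$\sum_{i:\lambda_i=\lambda}a_i\,\partial^\beta u_i\,\partial^{\beta'}u_i=0.$$

*Proof.* Use vector notation, with
$$[g,h]=\sum a_ig_ih_i,\qquad\Lambda=\operatorname{diag}(\lambda_i),\qquad G=\Delta+\Lambda,\qquad P=G-U=\operatorname{diag}(P_i).$$
Applying $d$ to the equations gives $P_i\,du_i=u_i\,dU$.

**Step 1: high-frequency response.** For a unit vector $\xi\in\mathbb R^3$, define
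$$y^{(-1)}=0,\qquad y^{(0)}=u,\qquad y^{(j)}=-2(\xi\cdot\partial)y^{(j-1)}-Py^{(j-2)}\quad(j\ge1).$$
We claim that, for $g\in\mathcal O^m$,
$$[g,du]=0\quad\Longrightarrow\quad[g,y^{(j)}]=0\ \text{ for all }j\text{ and }\xi.\tag{8}$$

By (O), choose $S\ne0$ and $S_i$ with $S\circ(a_ig_i)=S_iP_i$. Then
$$0=S[g,du]=\Big(\sum_iS_i\circ u_i\Big)dU.$$
The module is torsion-free and $dU\neq0$, so $\sum_i S_i\circ u_i=0$ in $\mathcal D$.

Now let $\mathcal D$ act on the Laurent series $\mathbb F((\tau^{-1}))$, with $\partial_l$ acting as $\partial_l+\tau\xi_l$. Denote this action by a dot. Then $P_i$ acts as $\tau^2+2\tau\,\xi\cdot\partial+P_i$, so the series $y=\sum_{j\ge0}\tau^{-2-j}y^{(j)}$ satisfies $P_i\cdot y_i=u_i$. Therefore
$$S\cdot[g,y]=\sum_iS_i\cdot u_i=\Big(\sum_iS_i\circ u_i\Big)\cdot1=0.$$
If the principal symbol of $S$ is nonzero at $\xi$, then $S$ acts injectively, as the highest power of $\tau$ shows. Such $\xi$ are dense in the sphere, and $[g,y^{(j)}]$ is polynomial in $\xi$. This proves (8).

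**Step 2: induction on moments.** Call $[\partial^\beta u,\Lambda^p\partial^{\beta'}u]$ a *moment of weight* $|\beta|+|\beta'|+2p$. We show that all moments vanish. The lemma then follows by polynomial interpolation in $\Lambda$.

The moments of weights $0$ and $1$ vanish because $[u,u]=0$. Let $n\ge2$, and assume that all moments of weight less than $n$ vanish.

Consider real polynomials $b(k,z)$, where $k_1,k_2,k_3$ have weight $1$ and $z$ has weight $2$. Let them act on $\mathcal O^m$ as $b(\partial,G)$. For $b$ homogeneous of weight $n$, put $\ell(b)=[u,bu]$.

Differentiating the moments of weight $n-1$ shows that, in a moment of weight $n$, a derivative can be moved from one side to the other with a change of sign. Each moment of weight $n$ therefore equals $\pm\ell\big(k^{\beta+\beta'}(z-|k|^2)^p\big)$. It suffices to prove $\ell=0$.

Call a monomial *mixed* if it is divisible both by $z$ and by some $k_l$.

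*The mixed monomials.* Since $Gu=f+Uu$, the induction hypothesis gives
$$[u,bf]=[u,bGu]\qquad\text{whenever $b$ has weight at most }n-2.\tag{9}$$
If $b$ has weight $n-3$, the right side vanishes, so $[u,bf]=0$. Applying $d$ gives $[bf,du]=0$. By (8) with $j=1$, we get $[bf,\partial_lu]=0$ for every $l$. Differentiating $[u,bf]=0$ now gives $[u,\partial_lbf]=0$. By (9), this says $\ell(k_lzb)=0$. Thus $\ell$ vanishes on all mixed monomials. (For $n=2$ there are none.)

*A relation between the remaining monomials.* The recursion shows that $y^{(n)}$ is $b_nu$ plus an $\mathcal O$-linear combination of vectors $\Lambda^p\partial^\beta u$ with $|\beta|+2p<n$. Here $b_n$ is the weight-$n$ part of $(1+2\xi\cdot k+z)^{-1}$. From $[u,u]=0$ we get $[u,du]=0$, so (8) gives $\ell(b_n)=0$. Dropping the mixed monomials,
$$\ell\big((2\xi\cdot k)^n\big)=\begin{cases}0,&n\text{ odd},\\ -(-1)^p\,\ell(z^p),&n=2p.\end{cases}\tag{10}$$

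*The monomial $z^p$, when $n=2p$.* The mean of $(\xi\cdot k)^n$ over the unit sphere is $|k|^n/(n+1)$. Averaging (10) gives
$$(-1)^p\ell(|k|^n)=-(n+1)2^{-n}\ell(z^p).$$
Put $c_n=1-(n+1)2^{-n}$, which is positive for $n\ge2$. Using (9),
$$[u,\Lambda^pu]=\ell\big((z-|k|^2)^p\big)=c_n\ell(z^p)=c_n[u,G^{p-1}f].$$
Applying $d$ to the two ends gives $[2\Lambda^pu-c_nG^{p-1}f,\,du]=0$. By (8) with $j=0$,
$$2[u,\Lambda^pu]=c_n[u,G^{p-1}f].$$
The last two displays force $\ell(z^p)=0$.

Now (10) gives $\ell((\xi\cdot k)^n)=0$ for all $\xi$, for either parity of $n$. These powers span the homogeneous polynomials of degree $n$ in $k$. Hence $\ell=0$. ∎

## 4. Proof of Theorem 4

Put $\rho=\rho_\gamma$ and $U=2(V+v[\rho]+e'(\rho))\in L^2$. An eigenfunction with $H_\gamma u=\varepsilon u$ satisfies
$$(\Delta+2\varepsilon-U)u=2Ku.\tag{11}$$
By elliptic regularity $u\in H^2_{\rm loc}$, so $u$ and $\rho$ are locally Hölder continuous.

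**Choice of a point.** We use the theorem of Jerison and Kenig [14]. On a connected open set in dimension three, let $u\in H^2_{\rm loc}$ satisfy $|\Delta u|\le W|u|$ with $W\in L^{3/2}_{\rm loc}$. If $u$ vanishes to infinite order at a point, then $u=0$.

If an eigenfunction $u$ vanishes on $B$, then so does $Ku$, by (11). By (Z), $Ku=0$ everywhere, and unique continuation gives $u=0$. Hence the open set $B'=B\cap\{\rho>0\}$ is nonempty. On $B'$, Schauder estimates applied repeatedly to the occupied orbitals and to $v[\rho]$ show that $U$ is smooth. All eigenfunctions are then smooth on $B'$.

Choose $x_0\in B'$ at which the derivatives of $V$ are algebraically independent over $\Bbbk_{x_0}$. Identify smooth functions with their Taylor series at $x_0$.

*The Taylor map is injective on each eigenspace.* Indeed, if $u$ has zero Taylor series, so does $Ku$. Analyticity and (Z) give $Ku=0$, and then $u=0$.

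**Construction of a variation.** Let $\mathrm{Der}$ be the set of derivations $\delta:\mathbb R\to\mathbb R$ that vanish on $\Bbbk_{x_0}$. These are additive maps obeying the Leibniz rule; no continuity is required.

In characteristic zero, a derivation can be prescribed arbitrarily on an algebraically independent family and extended to the whole field [15, Ch. VIII, §5]. Let each $\delta$ act on $\mathcal O$ coefficient by coefficient. It commutes with every $\partial_l$ and kills every $\zeta_j$. As $\delta$ ranges over $\mathrm{Der}$, the series $\delta V$ ranges over all of $\mathcal O$.

Let $dg$ be the class of $(\delta g)_{\delta\in\mathrm{Der}}$ in the product module $\mathbb F^{\mathrm{Der}}$ modulo its torsion submodule. This is a variation, and $d\zeta_j=0$. Hence $d(Ku)=0$ for every $u$. No nonzero differential operator annihilates all of $\mathcal O$, so $dV\ne0$.

**Passing to the effective potential.** We claim that $dU\ne0$. Suppose instead that $dU=0$.

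Applying $d$ to (11) gives $(\Delta+2\varepsilon_i-U)\,d\phi_i=0$ for each occupied orbital. So $d\phi_i=0$, and since $\gamma$ has finite rank, $d\rho=0$. Poisson's equation then gives $\Delta\,d(v[\rho])=0$, so $d(v[\rho])=0$.

Let $g=e'(\rho)$. If the series $\rho$ is constant, so is $g$, and $dg=0$. Otherwise choose $l$ with $\partial_l\rho\neq0$, and any $j\ne l$. The nonzero operator $(\partial_l\rho)\partial_j-(\partial_j\rho)\partial_l$ annihilates $g$, and $d$ kills its coefficients. It therefore annihilates $dg$, and again $dg=0$.

Thus $dV=\frac12dU-d(v[\rho])-dg=0$, a contradiction.

**Conclusion.** Let $A\in\mathcal C(H_\gamma)$ have zero density. Diagonalizing in each eigenspace, write $A=\sum a_iu_i\otimes u_i$ with orthonormal eigenfunctions $u_i$. Apply Lemma 6 to (11). For each eigenvalue, with index set $\mathcal I$, it gives
$$\sum_{i\in\mathcal I}a_i\,\partial^\beta u_i(x_0)\,\partial^{\beta'}u_i(x_0)=0\qquad\text{for all }\beta,\beta'.$$
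By injectivity of the Taylor map, the vectors $(\partial^\beta u_i(x_0))_{i\in\mathcal I}$ span $\mathbb R^{\mathcal I}$. So every $a_i$ vanishes. ∎

## 5. Nondegeneracy: proof of Theorem 1(a)

Let $\Sigma\subset\mathcal P\times L^2$ be the set of pairs $(\gamma,V)$ such that $\gamma$ is stationary for $V$ and $\Psi\mapsto\Phi\cdot\Psi$ is injective on $\ker q$.

*If $V$ is transcendental, every stationary pair $(\gamma,V)$ lies in $\Sigma$.* Suppose $\Psi\in\ker q$ and $\Phi\cdot\Psi=0$. By (1), the functional $(H_\gamma-\varepsilon_i)\psi_i$ vanishes on functions orthogonal to all the $\phi_j$. It also vanishes on each $\phi_j$, which is an eigenfunction orthogonal to $\psi_i$. So $H_\gamma\psi_i=\varepsilon_i\psi_i$. Hence
$$A=\sum_i(\phi_i\otimes\psi_i+\psi_i\otimes\phi_i)$$
lies in $\mathcal C(H_\gamma)$ and has zero density. Theorem 4 gives $A=0$, and so $\psi_i=A\phi_i=0$.

Now fix any pair $(\gamma,V)\in\Sigma$. Let $\mathcal G(\Psi,V)$ be the gradient of the energy in the chart at $\gamma$; it is a $C^1$ map. The kernel of $q$ is finite-dimensional, and the $w_j$ span a dense subspace of $L^2$. So for some $J$ the map
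$$\Gamma\mapsto\Big(\int w_j\,\Phi\cdot\Gamma\Big)_{j\le J}$$
is injective on $\ker q$.

It follows that the derivative of $(\Psi,t)\mapsto\mathcal G(\Psi,V+t\cdot w)$ at $(0,0)$ is onto. Indeed, its range is closed. A vector $\Gamma$ orthogonal to the range lies in $\ker q$ and satisfies $\int w_j\Phi\cdot\Gamma=0$ for $j\le J$, so it is zero.

Surjectivity of this derivative, and the Fredholm index zero of $\partial_\Psi\mathcal G$, persist on an open neighbourhood $\mathcal N$ of $(\gamma,V)$. For any $V'\in L^2$, the set
$$\{(\Psi,t):(\Psi,V'+t\cdot w)\in\mathcal N,\ \ \mathcal G(\Psi,V'+t\cdot w)=0\}$$
is therefore a second countable $C^1$ manifold of dimension $J$. Its projection to $t\in\mathbb R^J$ is singular exactly at the degenerate stationary states. By Sard's theorem for $C^1$ maps in equal dimensions, the corresponding values of $t$ form a null set.

Let $Z_{\mathcal N}$ be the projection to $L^2$ of the set of degenerate stationary pairs in $\mathcal N$. It is the projection of a Borel subset of a Polish space, hence universally measurable. By (F) it has probability zero.

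Countably many neighbourhoods $\mathcal N$ cover $\Sigma$. Almost every $V$ is transcendental and avoids all the corresponding sets $Z_{\mathcal N}$. This proves (a). ∎

## 6. Uniqueness and growth: the rest of Theorem 1

### 6.1 Uniqueness

Consider either model, and fix $J$. For every $V'$, the function $t\mapsto I(V'+t\cdot w)$ is concave and globally Lipschitz on $\mathbb R^J$. By Alexandrov's theorem [16, §6.4] it has a second-order Taylor expansion almost everywhere.

Hence, by (F), for almost every $V$ there are $p\in\mathbb R^J$ and $C_J>0$ with
$$I(V+t\cdot w)\ge I(V)+p\cdot t-C_J|t|^2\qquad\text{for all }t\in\mathbb R^J.$$
The set of such $V$ is an $F_\sigma$ set, so (F) does apply.

Put $m(\gamma)=(\int w_j\rho_\gamma)_{j\le J}$. Then $E(\gamma)+t\cdot m(\gamma)\ge I(V+t\cdot w)$. Choosing $t=(p-m(\gamma))/(2C_J)$ gives
$$E(\gamma)-I(V)\ge\frac{|m(\gamma)-p|^2}{4C_J}.$$
In particular $m(\gamma_0)=p$ for any minimizer $\gamma_0$. So, almost surely, for every $j$ and every admissible $\gamma$,
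$$\Big|\int w_j(\rho_\gamma-\rho_{\gamma_0})\Big|^2\le 4C_j\big(E(\gamma)-E(\gamma_0)\big).\tag{12}$$

Two minimizers therefore have the same density and the same Hamiltonian $H$. Their difference lies in $\mathcal C(H)$ and has zero density. By Theorem 4 they coincide. This proves (b).

### 6.2 The standard model

At the minimizer, $q$ is nonnegative and invertible, hence coercive. Put
$$\operatorname{dist}(\Phi,\Phi_0)=\min_{O\in O(N)}\|\Phi O-\Phi_0\|_{H^1}.$$
Then
$$E(\Phi)-E(\Phi_0)\ge c\operatorname{dist}(\Phi,\Phi_0)^2.\tag{13}$$
For small distances this follows from Taylor's formula, and for large distances from (4). In between it follows from uniqueness and the compactness of minimizing sequences. Since
$$\gamma-\gamma_0=\sum_i(\phi_i-\phi_{0,i})\otimes\phi_i+\sum_i\phi_{0,i}\otimes(\phi_i-\phi_{0,i}),$$
we have $\|\gamma-\gamma_0\|_*\le C\operatorname{dist}(\Phi,\Phi_0)$. This proves (c) on $\mathcal P$.

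Next suppose that the data $(V,\zeta)$ have a unique, nondegenerate minimizer $\gamma_0$. By (4), minimizers for data converging to $(V,\zeta)$ form a minimizing sequence for $(V,\zeta)$. They therefore converge to $\gamma_0$ in $\mathcal P$. On a small ball in the chart at $\gamma_0$, the Hessian is uniformly positive for all nearby data. The perturbed minimizer is thus unique and nondegenerate, which proves openness.

For density, approximate $V$ by a smooth $V_*$ and apply (a) and (b) with arbitrarily small $t_j$. For the joint statement, first approximate the $\zeta_j$ by linearly independent analytic functions.

### 6.3 The ensemble model

Let $H=H_{\gamma_0}$ and $\rho_0=\rho_{\gamma_0}$, and use the notation of (7). For $\gamma\in\mathcal K$, put
$$A=\gamma-\gamma_0,\qquad F=P_0AP_0,\qquad\mathcal L=\operatorname{Tr}HA,\qquad s^2=\mathcal L+\|F\|_{\rm HS}^2.$$

**Step 1: control away from the Fermi level.** Since $\operatorname{Tr}A=0$,
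$$\mathcal L=\operatorname{Tr}|H-\mu|P_-(1-\gamma)+\operatorname{Tr}(H-\mu)P_+\gamma P_+ .$$
On the range of $P_+$ we have $H-\mu\ge c(1-\Delta)$ as forms. Hence
$$\operatorname{Tr}P_-(1-\gamma)+T(P_+\gamma P_+)\le C\mathcal L.\tag{14}$$
Now $P_+A=P_+\gamma$ and $P_-A=-P_-(1-\gamma)$. As in [17], we use $\gamma^2\le\gamma$ and $(1-\gamma)^2\le1-\gamma$ to obtain $\|P_\pm A\|_*^2\le C\mathcal L$. The blocks $P_0AP_\pm$ are bounded by taking adjoints, since $P_0$ has finite rank. Thus
$$\|A-F\|_*^2\le C\mathcal L,\qquad\|A\|_*\le Cs.\tag{15}$$
It remains to prove $E(\gamma)-E(\gamma_0)\ge cs^2$.

**Step 2: a weighted space.** Let $Y\subset L^2$ be the Hilbert space with norm
$$\|g\|_Y^2=\int(1+\rho_0^{\alpha-1})g^2.$$
If $\alpha<1$, its elements vanish almost everywhere on $\{\rho_0=0\}$.

Suppose $|\rho-\rho_0|\le g+g'$ with $g,g'\ge0$. Applying (6) separately on $\{g\ge g'\}$ and on its complement gives
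$$\int|r(\rho_0,\rho)|\le C\big(\|g\|_Y^2+\|g'\|_2^2+\|g'\|_2^{1+\alpha}\big).\tag{16}$$

Let $R$ be the projector onto the range of $\gamma_0$. Let $R'=P_-+P_0-R$ be the projector onto the empty states at the Fermi level. We need two facts.

(i) *For $\phi\in\operatorname{Ran}R$, the map $\chi\mapsto\phi\chi$ is compact from $X$ to $Y$.* Indeed $\phi^2\le C\rho_0$, so
$$\|\phi\chi\|_Y^2\le C\int(\rho_0+\rho_0^\alpha)\chi^2\le C\|\chi\|_4^2.$$

(ii) *The product of two functions in $\operatorname{Ran}R'$ belongs to $Y$.* Take a unit vector $\psi\in\operatorname{Ran}R'$. By (7), $\gamma_0$ has a unit eigenvector $\phi\in\operatorname{Ran}P_0$ with positive occupation. For small $t>0$, the state $\gamma_0+t(\psi\otimes\psi-\phi\otimes\phi)$ is admissible and has $\mathcal L=0$. With $g=\psi^2-\phi^2$, minimality, (5) and (E2) give
$$c\int g^2(\rho_0+t|g|)^{\alpha-1}\le D(g,g)+C\|g\|_2^2.$$
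Letting $t\downarrow0$ shows $g\in Y$, by monotone convergence. By (i), $\phi^2\in Y$, so $\psi^2\in Y$. Polarization proves (ii).

**Step 3: splitting the density.** Write
$$A=\big(RA+(1-R)AR\big)+R'\gamma R'+\big(R'\gamma P_++P_+\gamma R'\big)+P_+\gamma P_+.$$
Let $g_1,\dots,g_4$ be the densities of these four terms, so that $\rho_\gamma-\rho_0=g_1+g_2+g_3+g_4$.

- If $(\phi_i)$ is an orthonormal basis of $\operatorname{Ran}R$, then $g_1=\sum\phi_i\chi_i$ with $\chi_i=(2-R)A\phi_i$. By (15), $\|\chi_i\|_{H^1}\le Cs$.
- Since $R'\gamma R'=R'FR'$, the function $g_2\ge0$ lies in a fixed finite-dimensional subspace of $Y$, and $\|g_2\|_Y\le Cs$.
- We have $g_4\ge0$ and, by (14), $\|g_4\|_2\le Cs^2$.
- Since $\gamma\ge0$, we have $|g_3|\le2\sqrt{g_2g_4}$. Hence $\|g_3\|_2\le Cs^{3/2}$.

In particular, the functions $(g_1+g_2)/s$ form a precompact subset of $Y$.

**Step 4: conclusion.** Suppose that along a sequence of states we have $s>0$ and $E(\gamma)-E(\gamma_0)=o(s^2)$.

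By (4), $s^2\le C(1+E(\gamma)-E(\gamma_0))$. So $s$ is bounded and the sequence is minimizing. By uniqueness, $\gamma\to\gamma_0$ in trace norm and $\rho_\gamma\to\rho_0$ in $L^2$. Then (5) gives $\mathcal L\to0$, and hence $s\to0$.

By (12), $\int w_j(\rho_\gamma-\rho_0)=o(s)$ for each $j$. Also $\|g_3+g_4\|_2=o(s)$. So every limit point of $(g_1+g_2)/s$ is orthogonal to all the $w_j$, and is therefore zero. Consequently
$$\|g_1+g_2\|_Y=o(s).\tag{17}$$

For $0<\theta\le1$,
$$|\rho_\gamma-\rho_0|\le\big(|g_1+g_2|+\theta g_2\big)+2\theta^{-1}g_4.$$
By (16) and (17), $\limsup s^{-2}\int|r(\rho_0,\rho_\gamma)|\le C\theta^2$. Since $\theta$ is arbitrary, this remainder is $o(s^2)$. Now (5) and $D\ge0$ give $\mathcal L=o(s^2)$.

By (15), along a subsequence $A/s$ converges in $\|\cdot\|_*$ to an operator $F_\infty=P_0F_\infty P_0$ with $\|F_\infty\|_{\rm HS}=1$. The formulas of Step 3 show that $(g_1+g_2)/s\to\rho_{F_\infty}$. So $\rho_{F_\infty}=0$ by (17). But $F_\infty\in\mathcal C(H)$, which contradicts Theorem 4. This completes the proof of Theorem 1. ∎

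## 7. Proofs of the corollaries

*Proof of Corollary 2.* Write $\gamma_0=\sum n_i\phi_i\otimes\phi_i$ with $n_i>0$ and $H_{\gamma_0}\phi_i=\varepsilon_i\phi_i$. Put $\eta=\eta(S)$.

The best approximations of the $\phi_i$ in $S$ have Gram matrix $1+O(\eta)$. For small $\eta$, orthonormalizing them gives $\tilde\phi_i\in S$ with $\|\tilde\phi_i-\phi_i\|_{H^1}\le C\eta$. The state $\tilde\gamma=\sum n_i\tilde\phi_i\otimes\tilde\phi_i$ is admissible, and
$$\operatorname{Tr}H_{\gamma_0}(\tilde\gamma-\gamma_0)=\sum_in_i\big\langle\tilde\phi_i-\phi_i,(H_{\gamma_0}-\varepsilon_i)(\tilde\phi_i-\phi_i)\big\rangle=O(\eta^2).$$
Its density satisfies
$$(\tilde\rho-\rho_0)^2\le2(\tilde\rho+\rho_0)\sum_in_i(\tilde\phi_i-\phi_i)^2.$$
By (6) and the embedding $X\subset L^4$, the other two terms in (5) are also $O(\eta^2)$. Hence $E(\gamma_S)-E(\gamma_0)\le C\eta^2$, and Theorem 1(c) gives $\|\gamma_S-\gamma_0\|_*\le C\eta$.

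Conversely, $\gamma_S\phi_i\in S$ and $\gamma_0\phi_i=n_i\phi_i$. Therefore $n_i\operatorname{dist}_{H^1}(\phi_i,S)\le\|\gamma_S-\gamma_0\|_*$. The lower bound for the energy now follows from Theorem 1(c). ∎

In the standard model, (13) also gives the orbital estimate $\operatorname{dist}(\Phi_S,\Phi_0)\le C\eta(S)$.

*Proof of Corollary 3.* We use the Łojasiewicz argument, as in [8]. By (3) and (4), the energies decrease to a limit $E_\infty$, the frames are bounded in $H^1$, and $\operatorname{Res}\Phi_k\to0$.

Every subsequence has a further subsequence along which the frames converge in $L^4$ and the multiplier matrices converge. All terms of $\operatorname{Res}\Phi_k$ other than $-\frac12\Delta\Phi_k$ then converge in $X^*$. So this subsequence converges in $H^1$ to a frame of a stationary state with energy $E_\infty$.

That state is nondegenerate. In its chart, $|E-E_\infty|\le C\|\Psi\|^2$, while the gradient has norm at least $c\|\Psi\|$ and at most $C\|\operatorname{Res}\Phi\|$. Since this holds near every limit point,
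$$E(\Phi_k)-E_\infty\le C\|\operatorname{Res}\Phi_k\|^2\le C'\big(E(\Phi_k)-E(\Phi_{k+1})\big)$$
for all large $k$. So $E(\Phi_k)-E_\infty$ decays geometrically. By (3), so does $\|\Phi_{k+1}-\Phi_k\|_{H^1}$. ∎

## 8. Proof of Theorem 5

**The example.** Take the torus with sides $2\pi L$, $2\pi L$ and $2\pi L^2$, where $L\le1/2$ is small. Rescale it to $(\mathbb R/2\pi\mathbb Z)^3$, with coordinates $(x,y,z)$. Normalize orbitals and densities with respect to the uniform probability measure. Then $-L^2\Delta$ becomes
$$\mathcal A=-\partial_x^2-\partial_y^2-L^{-2}\partial_z^2.$$

Let $\gamma_0$ be the projector onto the span of
$$1,\qquad\cos x+\cos y,\qquad\sin x+\sin y.$$
Its density is $\rho_0=3+2\cos(x-y)\ge1$. Choose $V$ to be minus the Hartree and exchange potentials of $\gamma_0$. This $V$ is analytic, and $H_{\gamma_0}=-\frac12\Delta$.

Put $\mathcal E(\gamma)=2L^2(E(\gamma)-E(\gamma_0))$ and $\sigma=\rho_\gamma-\rho_0$. Formula (5) becomes
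$$\mathcal E(\gamma)=\operatorname{Tr}\mathcal A\gamma-2+\frac1{2\pi^2}\sum_{k\ne0}\frac{|\hat\sigma(k)|^2}{k_1^2+k_2^2+L^{-2}k_3^2}-\nu\int\Big(\rho_\gamma^{4/3}-\rho_0^{4/3}-\tfrac43\rho_0^{1/3}\sigma\Big),\tag{18}$$
where $\nu=c_DL^{2/3}/\pi$. Since $\rho_0\ge1$, the last integrand lies between $0$ and $\sigma^2$.

The operator $\mathcal A$ dominates the standard Laplacian, so the Sobolev constants below do not depend on $L$. As in (4), $\mathcal E(\gamma)\le1$ implies $\operatorname{Tr}\mathcal A\gamma\le C$.

**The discretization.** Let $S_h$ be the space of continuous trilinear elements with $n$, $2n$ and $n$ cells in the three directions, and let $h=2\pi/n$. Clearly $\eta(S_h)=O(h)$.

For small $h$, the five lowest Galerkin eigenfunctions of $\mathcal A$ are $1$ and the normalized interpolants $c_x,s_x,c_y,s_y$ of $\cos x,\sin x,\cos y,\sin y$. They differ from their continuous counterparts by $O(h^2)$, uniformly. The one-dimensional eigenvalue formula $6(1-\cos h)/(h^2(2+\cos h))$ shows that their eigenvalues are $0,1+a,1+a,1+b,1+b$, with
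$$a=\frac{h^2}{12}+O(h^4),\qquad b=\frac{h^2}{48}+O(h^4).$$
All other Galerkin eigenvalues are at least $2$, by the min-max principle. We include the continuous problem as the case $h=a=b=0$.

**A lower bound.** Let $\gamma\in\mathcal K$ have range in $S_h$ and satisfy $\mathcal E(\gamma)\le1$. Let $n_0,n_x,n_y$ be its traces on the spans of $\{1\}$, $\{c_x,s_x\}$ and $\{c_y,s_y\}$. Let $Q$ project onto the orthogonal complement of these five functions. Put $n_Q=\operatorname{Tr}Q\gamma$ and $T_Q=\operatorname{Tr}\mathcal AQ\gamma Q$.

We have $n_0+n_x+n_y+n_Q=3$ and $T_Q\ge2n_Q$. For small $h$ it follows that
$$\operatorname{Tr}\mathcal A\gamma-2=(1+a)n_x+(1+b)n_y+T_Q-2\ \ge\ a+b+\tfrac{a-b}2(n_x-n_y)+(1-n_0)+\tfrac14T_Q.$$

Let $\Pi$ project onto the Fourier modes with $k_3=0$ and $k_1^2+k_2^2\le4$. Its range contains $\rho_0$ and all pairwise products of the five continuous eigenfunctions. We estimate the densities of the blocks of $\gamma$:

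- the density of $(1-Q)\gamma(1-Q)$ is bounded and lies within $O(h^2)$ of the range of $\Pi$;
- the density of the two off-diagonal blocks has $L^2$ norm at most $Cn_Q^{1/2}$, by the Cauchy–Schwarz inequality;
- the density of $Q\gamma Q$ has $L^2$ norm at most $CT_Q$.

Since $T_Q\le C$, we obtain $\|(1-\Pi)\sigma\|_2^2\le C(h^4+T_Q)$.

The Hartree term in (18) is at least $\|\Pi\sigma\|_2^2/(8\pi^2)$. Fix $L$ so small that the exchange term can be absorbed. Then
$$\mathcal E(\gamma)\ge a+b+\tfrac{a-b}2(n_x-n_y)+(1-n_0)+\tfrac18T_Q+c\|\Pi\sigma\|_2^2-Ch^4.\tag{19}$$

**Uniqueness.** For $h=0$, (19) shows that $\gamma_0$ minimizes $E$ on $\mathcal K$. It also shows that any minimizer $\gamma$ has $n_0=1$, $T_Q=0$ and $\sigma=0$. So $\gamma-\gamma_0$ is supported on the span of $c_x,s_x,c_y,s_y$ and has zero density.

The only linear relation among the ten products of these four functions is $c_x^2+s_x^2=c_y^2+s_y^2$. Hence $\gamma=\gamma_0+t(P_x-P_y)$, where $P_x$ and $P_y$ project onto the spans of the two pairs.

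For $\psi=\cos x-\cos y$ we get $\gamma\psi=t(\cos x+\cos y)$, and so $\langle\psi,\gamma\psi\rangle=0$. Since $\gamma\ge0$, this forces $t=0$.

**Degeneracy and loss of the rate.** For small $\theta$, let $\gamma^\theta$ be the projector onto the span of
$$1,\qquad \sqrt{\tfrac{1-\theta}2}\,c_x+\sqrt{\tfrac{1+\theta}2}\,c_y,\qquad \sqrt{\tfrac{1-\theta}2}\,s_x+\sqrt{\tfrac{1+\theta}2}\,s_y.$$
Its density is $3+2\sqrt{1-\theta^2}\cos(x-y)+O(h^2)$. By (18),
$$\mathcal E(\gamma^\theta)\le a+b-(a-b)\theta+C(\theta^4+h^4).$$

For $h=0$, this is a curve through $\gamma_0$ with nonzero velocity and with $\mathcal E=O(\theta^4)$. Since $q\ge0$, its velocity lies in $\ker q$. So $\gamma_0$ is degenerate.

For $h>0$, take $\theta=c_1h^{2/3}$ with $c_1$ small. Since $a-b=h^2/16+O(h^4)$, every discrete minimizer of either model satisfies
$$\mathcal E(\gamma_{S_h})\le a+b-ch^{8/3}.$$
By (19), it therefore has $|n_x-n_y|\ge c'h^{2/3}$. On the other hand, $\operatorname{Tr}(P_x-P_y)\gamma_0=0$, and the discrete projectors are within $O(h^2)$ of $P_x$ and $P_y$. Hence
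$$|n_x-n_y|\le2\|\gamma_{S_h}-\gamma_0\|_{\rm HS}+Ch^2.$$
The theorem follows. ∎

## 9. The whole space, and the scope of the results

**Molecules in $\mathbb R^3$.** Take $\Omega=\mathbb R^3$, $e'(0)=0$, and $V_*\in L^2+L^4$ satisfying (Z). This includes molecular Coulomb potentials. Let $(w_j)$ enumerate the functions $x^\beta e^{-|x|^2}$, and assume that the series in (2) also converges in $L^2$.

*Then, for almost every $V$, the standard model has at most one minimizer, and every stationary projector with all $\varepsilon_i<0$ is nondegenerate.*

Indeed, the proof of Theorem 4 is local and Section 6.1 uses no compactness, so both apply with parameter space $V_*+L^2$. Section 5 needs only the $C^2$ regularity of the energy, which still follows from (E1), and the Fredholm property. The functions $V$, $v[\rho]$, $e'(\rho)$ and $\rho e''(\rho)$ lie in finite sums of spaces $L^p$ with $2\le p<\infty$. The map $\Psi\mapsto\Phi\cdot\Psi$ is compact from $H^1$ to $L^{6/5}$, where $D$ is bounded. So $q$ is a compact perturbation of the coercive form $\sum_i(\frac12\|\nabla\psi_i\|_2^2+|\varepsilon_i|\,\|\psi_i\|_2^2)$.

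**What is not proved.** The constants depend on $V$ and are not explicit. The results do not decide nondegeneracy for a prescribed potential, or for almost every position of the nuclei. Projectors that do not satisfy (Z) are covered only after an arbitrarily small perturbation. Complex orbitals and gradient-corrected functionals are not treated.
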